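\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\db}{\bar\partial}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\begin{document}
\title{Complete solutions of the IIB system with five-branes on algebraic space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the IIB system on $\C^3$ with a five-brane source along an arbitrary smooth algebraic curve transverse to the plane at infinity, and with arbitrary positive charges on its components. No symmetry, planarity or smallness is assumed. The solutions are complete on the complement of the curve and asymptotically flat away from it. Unless the curve is a line, the Bismut connection has holonomy $\mathrm{SU}(3)$. This gives complete non-K\"ahler Bismut--Hermitian--Einstein metrics with full holonomy on infinitely many homotopy types of simply connected $6$-manifolds. The solutions are limits of the pluriclosed flow.
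\end{abstract}
\maketitle

\section{Introduction}

Let $(\omega,\Omega)$ be an $\mathrm{SU}(3)$--structure and $\phi$ a function. The \emph{IIB system with five-branes} of charges $c_j>0$ on holomorphic curves $S_j$ is
\begin{equation}\label{eq:IIB}
d(e^{-2\phi}\Omega)=0,\qquad d(e^{-2\phi}\omega^2)=0,\qquad dd^c\omega=-4\pi^2\sum_j c_j\,\delta_{S_j}.
\end{equation}
Here $d^c=i(\db-\partial)$ and $\delta_{S_j}$ is the current of integration. Away from the curves, a solution is a Bismut--Hermitian--Einstein (BHE) metric with Bismut holonomy in $\mathrm{SU}(3)$, and a steady gradient generalized Ricci soliton \cite[\S2.1]{FGF}. Compact solutions without sources are K\"ahler. The basic existence question is therefore a non-compact one: which curves carry five-branes, and is the resulting geometry complete?

The known answers use symmetry. For parallel lines in $\C^3$, the ansatz of Callan--Harvey--Strominger \cite{CHS} reduces \eqref{eq:IIB} to the Laplace equation on $\C^2$. Foscolo--Garcia-Fernandez \cite{FGF} and Podest\`a--Raffero \cite{PR1} used cohomogeneity one methods to construct complete sourceless solutions with full holonomy on the deformed conifold. On the resolved conifold, \cite{FGF} shows that non-K\"ahler invariant solutions require a source, and constructs solutions which are incomplete at their inner end. Further complete BHE threefolds with large symmetry group appear in \cite{PR2}, and compact ones, whose holonomy is necessarily smaller, in \cite{ALLR}.

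In supergravity, the construction of fully localised branes on curved or intersecting holomorphic curves is an old problem. For curves in a plane, Fayyazuddin--Smith \cite{FS} reduced its M-theory version to a scalar Monge--Amp\`ere type equation. This equation was studied to second order in the charge in \cite{GKMT}, and solved for special configurations smeared along a transverse circle in \cite{MR}. For a curve which is not contained in parallel planes no scalar reduction is known, and \eqref{eq:IIB} must be treated as a nonlinear system. This is what we do here.

Call an algebraic curve $S\subset\C^3$ \emph{admissible} if its closure $\bar S\subset\PP^3$ is smooth and transverse to the plane at infinity. It may be disconnected. Every smooth projective space curve is admissible in a generic affine chart. Write $I$ for the Euclidean metric, and $\pi^\perp(z')$ for its composition with the orthogonal projection onto the normal space of $S$ at $z'$.

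\begin{mtheorem}\label{thm:A}
Let $S\subset \C^3$ be an admissible curve with components $S_1,\dots,S_n$, and let $c_1,\dots,c_n>0$. There is a smooth solution $(\omega,\Omega,\phi)$ of the IIB system on $M=\C^3\setminus S$, with $e^{-2\phi}\Omega=dz_1\wedge dz_2\wedge dz_3$, which has the following properties.
\begin{enumerate}
\item The form $\omega$ is locally integrable on $\C^3$, and \eqref{eq:IIB} holds in the sense of currents.
\item The metric $g$ is complete, and $g\geq I$.
\item As $\varrho=\operatorname{dist}(z,S)\to\infty$ we have $\phi\to0$ and, with all derivatives,
\begin{equation}\label{eq:asymp}
g(z)=I+\sum_j\frac{c_j}{\pi}\int_{S_j}\frac{\pi^\perp(z')}{|z-z'|^4}\,dA(z')+O(\varrho^{-3}).
\end{equation}
\item Near a point of $S=\{y_1=y_2=0\}$, the metric $g$ is equivalent to the cylindrical model $I+|dy|^2/|y|^2$ up to factors bounded by a power of $|\log\varrho|$.
\end{enumerate}
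\end{mtheorem}

The integral in \eqref{eq:asymp} solves the linearised problem. For a line it gives the Callan--Harvey--Strominger solution. Theorem \ref{thm:A} says that this linear superposition is always the far field of an exact complete solution, however strong the charges are.

\begin{mtheorem}\label{thm:B}
If $S$ is not a line, the Bismut connection of the solution in Theorem \ref{thm:A} has holonomy $\mathrm{SU}(3)$. In particular, complete non-K\"ahler BHE metrics with full holonomy exist on simply connected $6$-manifolds with arbitrarily large $b_3$ and $b_4$.
\end{mtheorem}

\begin{remark*}
The solutions are obtained as subsequential limits of the pluriclosed flow of Streets--Tian \cite{ST}. We use the description of this flow by Hermitian metrics on a holomorphic Courant algebroid, due to Garcia-Fernandez--Jordan--Streets \cite{GFJS}, who built on \cite{Bismut,St1,JS}. Courant algebroids attached to cycles of codimension two appear in \cite{PS}. Streets \cite{St2} recently proved the maximal existence conjecture for the flow on compact K\"ahler backgrounds. Our background is neither compact nor K\"ahler, and we do not use that result.
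\end{remark*}

\begin{remark*}
We do not prove uniqueness, and we do not treat singular curves or curves tangent to the plane at infinity.
\end{remark*}

\subsection*{Plan of the paper}
Section \ref{sec:eq} collects the evolution equations. In Section \ref{sec:initial} we build a complete initial metric with the correct source, together with holomorphic sections of polynomial growth which control the flow. Section \ref{sec:long} proves existence for all time.

The main estimates, which are uniform in time, are in Section \ref{sec:uniform}. They come from a continuity argument at a large scale $R$, with three steps.
\begin{enumerate}
\item A barrier propagates bounds from distance $R$ all the way down to the branes.
\item The deviation of the flow from its initial value is a closed $2$-form, so it decays faster than the field of a brane.
\item The inequality $g\geq I$ and the Bianchi identity give a Lelong--Jensen inequality. It converts this faster decay into smallness at scale $R$.
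\end{enumerate}
In Section \ref{sec:proof} we pass to the limit, prove completeness, and compute the asymptotics and the holonomy.

\section{The equations}\label{sec:eq}

We write $A\lesssim B$ if $A\leq CB$, and $A\approx B$ if also $B\lesssim A$. Unless stated otherwise, constants depend only on $S$, the $c_j$ and the order of differentiation.

\subsection{The IIB system and the pluriclosed flow}
Let $\omega=\frac i2 g_{i\bar j}\,dz_i\wedge d\bar z_j$ be a Hermitian metric on an open subset of $\C^3$. Put
\[
e^{4\phi}=\det g,\qquad \Omega=e^{2\phi}dz_1\wedge dz_2\wedge dz_3,\qquad a^{i\bar j}=e^{2\phi}g^{i\bar j},
\]
\[
T_{ij\bar k}=\partial_ig_{j\bar k}-\partial_jg_{i\bar k},\qquad
E_p=g^{i\bar q}\partial_ig_{p\bar q}-\tfrac12\partial_p\log\det g .
\]
Then $(\omega,\Omega)$ is an $\mathrm{SU}(3)$--structure solving the first equation of \eqref{eq:IIB}, and
\begin{equation}\label{eq:diva}
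\partial_ia^{i\bar j}=-a^{p\bar j}E_p .
\end{equation}
The second equation of \eqref{eq:IIB} says that $\partial_ia^{i\bar j}=0$, so it is equivalent to $E=0$. Applying $\partial_{\bar j}$ to \eqref{eq:diva} shows that $g^{p\bar j}\partial_{\bar j}E_p$ is always real.

When $dd^c\omega=0$, the pluriclosed flow can be written in two equivalent ways \cite{ST}:
\begin{equation}\label{eq:PCF}
\partial_tg_{i\bar j}=\partial_{\bar j}E_i+\partial_i\overline{E_j}=-\mathsf S_{i\bar j}+\mathsf Q_{i\bar j}.
\end{equation}
Here $\mathsf S$ is the second Chern--Ricci tensor and, in a unitary frame, $\mathsf Q_{i\bar j}=T_{ai\bar p}\overline{T_{aj\bar p}}$. We set $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ and $\square=\partial_t-\Delta$, and we write $\Delta_0$ for the operator $\Delta$ of the flat metric. Define
\[
\alpha=\int_0^tE\,dt,\qquad \beta_{ij}=\partial_i\alpha_j-\partial_j\alpha_i,\qquad F=d\Imag\alpha .
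\]
The closed $2$-form $F$ has $(1,1)$--part $\omega-\omega_0$, and its $(2,0)$--part is a constant multiple of $\beta$. If $T^0$ is the initial torsion, then $T_{ij\bar k}=T^0_{ij\bar k}+\partial_{\bar k}\beta_{ij}$.

Let $\cQ$ be the holomorphic bundle $T^{1,0}\oplus\Lambda^{1,0}$ whose holomorphic sections are the pairs $s=(V,\xi)$ with
\[
\db V=0,\qquad \partial_{\bar k}\xi_j=V^iT^0_{ij\bar k}.
\]
It carries the Hermitian metrics $G=G_t$ given by $|s|^2=|V|^2_g+|\xi+\iota_V\beta|_g^2$. Note that $\det(G_0^{-1}G)=1$, and that $G$ restricts to $g^{-1}$ on $\Lambda^{1,0}$.

\subsection{Subsolutions}
Parts (i) and (iii) of the next lemma go back to \cite{St1,JS,GFJS}. We give the proofs to fix conventions.

\begin{lemma}\label{lem:sub}
The following hold along \eqref{eq:PCF}, with $\nabla$ denoting Chern connections.
\begin{enumerate}
\item[(i)] Holomorphic sections of $\cQ$ satisfy $\square|s|^2=-|\nabla s|^2$. Hence $\square\log\sum_a|s_a|^2\leq0$ for any finite family of them without common zeros.
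\item[(ii)] $\square|E|^2\leq0$.
\item[(iii)] If $\nabla^0$ is a flat holomorphic connection on $\cQ$ and $\Upsilon=\nabla-\nabla^0$, then $\square|\Upsilon|^2\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work at a point where $g=I$. In the Bochner formula the tensor $\mathsf S$ cancels against the time derivative of the metric. For a $(1,0)$--form $\zeta$ and a holomorphic vector field $V$ this gives
\begin{align}
\square|\zeta|^2&=2\Real\langle\partial_t\zeta-\nabla_a\nabla_{\bar a}\zeta,\zeta\rangle-|\nabla^{1,0}\zeta|^2-|\db\zeta|^2-\sum_{a,p}|T_{ac\bar p}\overline{\zeta_c}|^2,\label{eq:boch}\\
\square|V|^2&=-|\nabla V|^2+|\iota_VT|^2.\notag
\end{align}

(i) Put $\zeta=\xi+\iota_V\beta$, so that $\db\zeta=\iota_VT$. Expanding both sides shows that $\nabla_kT_{ij\bar k}=\partial_iE_j-\partial_jE_i$. Therefore $\partial_t\zeta_j-\nabla_k\nabla_{\bar k}\zeta_j=-\nabla_kV^i\,T_{ij\bar k}$. Adding the two formulae above,
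\[
\square|s|^2=-\sum_{i,k}|\nabla_kV^i+\overline{T_{ij\bar k}}\zeta_j|^2-|\nabla^{1,0}\zeta|^2 .
\]
The two terms are the components of $\nabla s$, since pairing them with $(V,\zeta)$ gives $\partial_k|s|^2$. The last claim in (i) follows from the Cauchy--Schwarz inequality.

(ii) Differentiating the definition of $E$ gives $\partial_tE_p=\nabla_i\dot g_{p\bar i}-\frac12\nabla_p\dot g_{i\bar i}$. Substitute \eqref{eq:PCF}, and use $[\nabla_i,\nabla_p]=-T_{ip\bar r}\nabla_r$ and the reality of $\nabla_{\bar i}E_i$. We get
\begin{equation}\label{eq:E}
\partial_tE_p-\nabla_i\nabla_{\bar i}E_p=-T_{ip\bar r}\,\overline{\nabla_{\bar r}E_i}.
\end{equation}
By \eqref{eq:boch}, $\square|E|^2=-|\nabla^{1,0}E|^2-\sum_{i,r}|\nabla_{\bar r}E_i+T_{ip\bar r}\overline{E_p}|^2$.

(iii) In a $\nabla^0$--parallel frame $\Upsilon=\partial G\,G^{-1}$, and (i) is equivalent to
\begin{equation}\label{eq:G}
\partial_tG\,G^{-1}=g^{a\bar b}\partial_{\bar b}(\partial_aG\,G^{-1}).
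\end{equation}
So the curvature of $G$ also cancels against $\partial_tG$, and \eqref{eq:boch} holds for forms with values in $\operatorname{End}\cQ$. By \eqref{eq:G} and the Bianchi identity for $G$,
\[
\partial_t\Upsilon_c=\nabla_c\nabla_{\bar a}\Upsilon_a=\nabla_a\nabla_{\bar a}\Upsilon_c+T_{ac\bar p}\nabla_{\bar a}\Upsilon_p .
\]
Hence $\square|\Upsilon|^2=-|\nabla^{1,0}\Upsilon|^2-\sum_{a,p}|\nabla_{\bar a}\Upsilon_p-\overline{T_{ac\bar p}}\Upsilon_c|^2$.
\end{proof}

We need a local form of the regularity theory of \cite{SW,St1,JS}. The proof uses the Liouville argument of Streets--Warren.

\begin{lemma}\label{lem:reg}
Suppose that the flow is defined on $B_1\times((t_0-1,t_0]\cap[0,\infty))$, where $B_1$ is a coordinate ball. Suppose that $\cQ$ has a holomorphic frame in which $G_0$ is bounded with all derivatives, and that the matrices $G^{\pm1}$ and $g^{\pm1}$ are bounded. Then all derivatives of $G$ and $g$ are bounded on $B_{1/2}\times\{t_0\}$, in terms of these bounds only.
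\end{lemma}

\begin{proof}
The entries of $g^{-1}$ are the inner products of the holomorphic sections $(0,dz_a)$, which have bounded coefficients in the frame. So \eqref{eq:G} is a uniformly parabolic system for $G$ with quadratic gradient terms. By Schauder theory it suffices to bound $\partial G$.

If this fails, rescale parabolically at points where $|\partial G|$, weighted by the parabolic distance to the boundary, is maximal. The boundary here does not include $t=0$. A subsequence converges to a bounded non-constant solution on $\C^3$ with constant determinant. It is either ancient or has constant initial value. For each constant vector $v$, the function $G(v,v)$ is a bounded subsolution.

In the ancient case, the weak Harnack inequality shows that $G(v,v)$ converges in measure to its supremum on the cylinders $B_\lambda\times(-4\lambda^2,-3\lambda^2)$ as $\lambda\to\infty$. These suprema therefore define a Hermitian form $G_\infty\geq G$ with $\det G_\infty=\det G$. In the other case the maximum principle gives the same conclusion, with $G_\infty$ the initial value. Hence $G=G_\infty$ is constant, a contradiction.
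\end{proof}

\section{Five-brane models and the initial metric}\label{sec:initial}

Let $\Pi$ be the plane at infinity, $r^2=1+|z|^2$, $\psi=\log r^2$ and $\FS=i\partial\db\psi$. Choose polynomials $P=(P_1,\dots,P_N)$ of degree at most $D$ which generate the twisted ideal sheaf $\mathcal I_{\bar S}(D)$. Set
\[
\rho^2=|P|^2/r^{2D-2},\qquad \Theta=i\partial\db\log|P|^2 .
\]
By admissibility, $\rho\approx\operatorname{dist}(\cdot,S)\lesssim r$ and $|\nabla^j\rho|\lesssim\rho^{1-j}$. The form $\Theta$ is semipositive. The sum $\Theta+\FS$ extends to a K\"ahler form on the blow-up of $\PP^3$ along $\bar S$, because this blow-up embeds in $\PP^3\times\PP^{N-1}$. In particular
\begin{equation}\label{eq:trTheta}
\tr_I(\Theta+\FS)\gtrsim\rho^{-2}.
\end{equation}

Cover $\PP^3$ by finitely many small polydiscs $\cU$ with coordinates $(y_1,y_2,x)$, chosen as follows. The set $\bar S\cap\cU$ is empty or equals $\{y=0\}$. The set $\Pi\cap\cU$ is empty or equals $\{x=0\}$, and in that case $1/x$ is a linear coordinate on $\C^3$. Multiplying $P$ by a constant, we may assume that $\{\rho\leq1\}$ is compactly contained in the union of the charts meeting $\bar S$. A \emph{logarithmic} $p$-form on $\cU$ is a smooth section, over the blow-up of $\cU$ along $\bar S$, of the bundle of $(p,0)$--forms with logarithmic poles along $\Pi$ and the exceptional divisor.

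\subsection{The local model}
The Boothby metric $g^B=|dy|^2/|y|^2$ on $\C^2\setminus\{0\}$ has K\"ahler form
\[
\omega_B=\tfrac12(i\partial\db\ell+i\partial\ell\wedge\db\ell),\qquad \ell=\log|y|^2,
\]
and $dd^c\omega_B=-4\pi^2\delta_{\{y=0\}}$. Its torsion $T^B$ satisfies $\db(\bar y_1/|y|^2)=y_2T^B_{12}$ and $\db(\bar y_2/|y|^2)=-y_1T^B_{12}$. So the bundle $\cQ$ of $c\,g^B$ has the holomorphic sections
\begin{equation}\label{eq:frame}
\Big(y_1\partial_1,-\frac{c\bar y_2dy_2}{|y|^2}\Big),\ \ \Big(y_2\partial_1,\frac{c\bar y_1dy_2}{|y|^2}\Big),\ \ \Big(y_2\partial_2,-\frac{c\bar y_1dy_1}{|y|^2}\Big),\ \ \Big(y_1\partial_2,\frac{c\bar y_2dy_1}{|y|^2}\Big).
\end{equation}
They are orthogonal and have constant length $\sqrt c$.

\subsection{The initial metric}

\begin{prop}\label{prop:initial}
There is a Hermitian metric $g_0\geq I$ on $M$ with the following properties.
\begin{enumerate}
\item[(i)] $dd^c\omega_0=-4\pi^2\sum c_j\delta_{S_j}$.
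\item[(ii)] $|\nabla^j(g_0-I)|\lesssim\rho^{-3/2-j}$ on $\{\rho\geq1\}$.
\item[(iii)] On $\{\rho\leq1\}$ we have $g_0\approx I+|dy|^2/|y|^2$. The metric $g_0$ is complete, with bounded geometry in holomorphic charts.
\item[(iv)] On each $\cU$ we have $T^0=cT^B+\db\beta_0$ for a logarithmic $2$-form $\beta_0$. Here $c=c_j$ if $\cU$ meets $\bar S_j$, and $c=0$ if $\cU$ misses $\bar S$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $P_j$ and $\Theta_j$ as above for the connected curve $\bar S_j$. Let $Y$ be the blow-up along $\bar S_j$, with exceptional divisor $\mathcal E$. Since $\int_{\mathcal E}\FS^2=0$ and $\int_{\mathcal E}\Theta_j\wedge\FS>0$, there is $a\in\R$ with $\int_{\mathcal E}(\Theta_j-a\FS)^2=0$. The group $H^2(Y;\R)$ is spanned by $[\FS]$ and $[\mathcal E]$. By Poincar\'e duality and the $\partial\db$--lemma,
\[
(\Theta_j-a\FS)^2=b\,\FS^2+i\partial\db\eta
\]
for some $b\in\R$ and some smooth real $(1,1)$--form $\eta$ on $Y$. Put $u=\log|P_j|^2-a\psi$ and
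\[
\kappa_j=i\partial u\wedge\db u-b\,i\partial\psi\wedge\db\psi+\eta+A\big(\Theta_j+\FS+i\partial\db(\psi^2)\big).
\]
The identity $i\partial\db(i\partial u\wedge\db u)=-(i\partial\db u)^2$ shows that $\kappa_j$ is pluriclosed on $\C^3\setminus S_j$. For large $A$ we have $\kappa_j\geq i\partial u\wedge\db u+\Theta_j+\FS$. Let $\omega_0=\omega_{\C^3}+\frac12\sum c_j\kappa_j$.

Property (ii) holds because the terms of $\kappa_j$ are $O(\rho^{-2}+r^{-2}\log r)$ with scale-invariant derivatives. On a chart meeting $\bar S_j$ we have $u=\ell+\lambda\log|x|^2+v$, with $v$ smooth on the blow-up and $\lambda=0$ if $\cU$ misses $\Pi$. This gives the equivalence in (iii). Around a point $(y^0,x^0)$ with $\rho\leq1$, take as coordinates $(y-y^0)/|y^0|$ and $x-x^0$, or $1/x-1/x^0$ in a chart at infinity. On a ball of fixed size in these coordinates, $g_0$ is uniformly positive and has bounded derivatives. This proves (iii).

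For (iv), note that
\[
-\partial(\partial u\wedge\db u)=(\partial\ell+\lambda\,dx/x+\partial v)\wedge\partial\db u,\qquad \partial\db u=\partial\db\ell+\partial\db v .
\]
Up to sign, $(dx/x)\wedge\partial\db u$ is $\db$ of the logarithmic form $(dx/x)\wedge\partial u$. Similarly $\partial\ell\wedge\partial\db v$ is $\db(\partial\ell\wedge\partial v)$ plus a form which is smooth on the blow-up. The terms coming from $\psi$ and from the other components are treated in the same way, without $\ell$. So, modulo $\db$ of a logarithmic form, $T^0-cT^B$ is a smooth $\db$--closed $(2,1)$--form on the blow-up of $\cU$.

If $\cU$ misses $\bar S$, this form is $\db$--exact. Otherwise the blow-up is the product of a blown-up bidisc and a disc. By the K\"unneth formula, its $H^{2,1}$ is represented by the forms $f(x)\,dx\wedge\partial\db\ell$ with $f$ holomorphic. These are $\db$ of logarithmic forms, which proves (iv).

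Finally, $\omega_0$ and $\beta_0$ are $O(\rho^{-2})$ near $S$, which has real codimension four. So (iv) holds as an identity of currents on $\cU\setminus\Pi$, and (i) follows.
\end{proof}

\subsection{Holomorphic sections}
On a chart $\cU$ meeting $\bar S$, consider the following six holomorphic sections of $\cQ$:
\begin{itemize}
\item the four sections \eqref{eq:frame}, with $\iota_V\beta_0$ added to the second component;
\item $(X,\iota_X\beta_0)$ and $(0,dx)$ with $X=\partial_x$, if $\cU$ misses $\Pi$;
\item $(X,\iota_X\beta_0)$ and $(0,dx/x^2)$ with $X=x^2\partial_x$, if $\cU$ meets $\Pi$.
\end{itemize}
We call them the \emph{standard frame}. On $\{\rho\leq1\}$, the matrix of $G_0$ in this frame is uniformly positive, and it has bounded derivatives in the charts of Proposition \ref{prop:initial}(iii). By Hartogs' theorem the transition matrices between standard frames extend across $S$. So $\cQ$ extends to a holomorphic vector bundle on $\C^3$.

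On balls of radius comparable to $\rho\geq1$ we use the frame $(\partial_i,\iota_{\partial_i}\beta_0')$, $(0,dz_i)$ instead. Here $\db\beta_0'=T^0$ and $|\nabla^j\beta_0'|\lesssim\rho^{-3/2-j}$.

\begin{lemma}\label{lem:sections}
There are an integer $m$ and finitely many global holomorphic sections $s_a$ of $\cQ$ such that, whenever $g\geq I$, the function $\sigma=r^{-2m}\sum_a|s_a|^2$ satisfies
\[
\sigma\approx\tr(G_0^{-1}G)\ \text{ on }\{\rho\leq1\},\qquad
\sigma\approx\rho^2\Big(\tr_I g+\sum_i|\iota_{\partial_i}\beta|_g^2\Big)\ \text{ on }\{\rho\geq1\}.
\]
In particular, on all of $M$,
\begin{equation}\label{eq:sigma}
\rho^2\tr_Ig\lesssim\sigma,\qquad \square\log\sigma\leq m\Delta\psi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the sheaf of vector fields on $\PP^3$ tangent to both $\Pi$ and $\bar S$. By Proposition \ref{prop:initial}(iv) and \eqref{eq:frame}, each local section $V$ of $\mathcal T$ lifts to a holomorphic section $(V,\xi)$ of $\cQ$ with $\xi$ logarithmic. Two such lifts differ by a holomorphic section of $\Omega^1(\log\Pi)\cong\mathcal O(-1)^{3}$. Since $H^1(\PP^3,\mathcal O(l))=0$ for all $l$, every global section of $\mathcal T(m)$ has a global lift. These global sections are the polynomial vector fields of degree at most $m+1$ which are tangent to $S$.

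Let the $s_a$ consist of:
\begin{itemize}
\item lifts of a basis of the vector fields of degree at most $m+1$ which vanish on $S$;
\item lifts of a basis of the vector fields of degree at most $m$ which are tangent to $S$;
\item the sections $(0,p\,dz_i)$, where $p$ is a monomial of degree at most $m$.
\end{itemize}
By Serre's theorem, for large $m$ the first two families of vector fields generate $\mathcal I_{\bar S}\cdot T(-\log\Pi)(m)$ and $\mathcal T(m-1)$, respectively.

Consider a chart at infinity meeting $\bar S$. There, the sections $r^{-m}s_a$ and the following list are linear combinations of each other with bounded coefficients: the lifts of $y_a\partial_{y_b}$, $y_ax\partial_x$ and $x^2\partial_x$, together with the $(0,dz_i)$. On $\{\rho\leq1\}$ we have $|y|\lesssim|x|$. So all members of the list have bounded $G_0$--norm, and they span the standard frame with bounded coefficients. On $\{\rho\geq1\}$, their vector parts are $O(\rho)$ and span each $\rho\,\partial_i$ with bounded coefficients, while their form parts are $O(1)$ in the Euclidean norm. The other charts are treated in the same way. This proves the two equivalences, and \eqref{eq:sigma} follows from them and Lemma \ref{lem:sub}(i).
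\end{proof}

\section{Solutions for all time}\label{sec:long}

\begin{prop}\label{prop:long}
The flow \eqref{eq:PCF} starting at $g_0$ exists on $M\times[0,\infty)$. It satisfies $g\geq I$, $|E|\lesssim1$ and $dd^c\omega=-4\pi^2\sum c_j\delta_{S_j}$ for all $t$. On each finite time interval, $G$ is uniformly equivalent to $G_0$ with bounded geometry, and $\rho^{5/2}|\partial_tF|$ is bounded on $\{\rho\geq1\}$.
\end{prop}

\begin{proof}
The system $\partial_tg=-\mathsf S+\mathsf Q$ is quasilinear and strictly parabolic. Since $g_0$ has bounded geometry, the system has a short-time solution in uniform H\"older spaces. The two right-hand sides of \eqref{eq:PCF} differ by a trace of $\partial\db\omega$. Hence the closed form $\partial\db\omega$ solves a homogeneous linear parabolic equation with bounded coefficients, and it stays zero on $M$.

We may apply the maximum principle to bounded functions as long as the solution has bounded geometry. Lemma \ref{lem:sub}(i), applied to $(0,\xi)$ with $\xi$ a constant covector, gives $g\geq I$. Lemma \ref{lem:sub}(ii) gives $|E|\lesssim1$.

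Since $g\geq I$, we have $|\Delta f|\lesssim|\nabla^2f|_I$ for every function $f$. By \eqref{eq:sigma}, it follows that $\square\log(\sigma/(1+\rho^2))\leq C$. Therefore $\sigma\lesssim e^{Ct}(1+\rho^2)$. Lemma \ref{lem:sections} and the identity $\det(G_0^{-1}G)=1$ now show that $G$ is uniformly equivalent to $G_0$ on finite intervals. Lemma \ref{lem:reg} bounds all derivatives, so the solution extends to all times.

Comparison with $Ce^{Ct}(1+\rho^2)^{-5/2}$ gives $|E|^2\lesssim e^{Ct}\rho^{-5}$ on $\{\rho\geq1\}$. Schauder estimates for the linear equation \eqref{eq:E} then give the bound on $\partial_tF=d\Imag E$. Near $S$ we have $|\alpha|_I=O(\rho^{-1})$ and $|F|_I=O(\rho^{-2})$ at each time. So $F=d\Imag\alpha$ holds as currents on $\C^3$, and $dd^c\omega=dd^c\omega_0$.
\end{proof}

\section{Estimates uniform in time}\label{sec:uniform}

From now on $k=g-I\geq0$, and the norms and derivatives of $k$, $\beta$ and $F$ are Euclidean. For large $R$ and $t_1>0$, consider the hypothesis
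\begin{equation}\label{eq:H}
|F|\leq(R/\rho)^{3/2}\quad\text{on }\{\rho\geq R\}\times[0,t_1].
\end{equation}
We will show that it improves itself. Constants in this section are independent of $R$ and $t_1$.

\subsection{A barrier near the branes}
On $\{\rho\leq R\}$ put $\tau=\log(R^2/\rho^2)\geq0$. We have $i\partial\db\tau=-(\Theta+\FS)+D\FS$. So \eqref{eq:trTheta} and \eqref{eq:sigma} give
\begin{equation}\label{eq:drift}
\Delta\tau\leq-c_0/\sigma+D\Delta\psi
\end{equation}
for some $c_0>0$. Since $g\geq I$, we also have $0\leq\Delta\psi\leq3r^{-2}$ and $|\partial\psi|_g^2\leq r^{-2}$.

The function $\tau+|z|^2+Ct$ is a supersolution of $\square$, and it is proper on $\{\rho\leq R\}$. Consequently the maximum principle holds there for subsolutions which are bounded above.

The term $m\Delta\psi$ in \eqref{eq:sigma} cannot be absorbed by a plurisuperharmonic function which is bounded below. The barrier below uses $-\psi$ where $\sigma$ may be large. Elsewhere it uses the first term of \eqref{eq:drift}.

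\begin{lemma}\label{lem:barrier}
Assume \eqref{eq:H}. On $\{\rho\leq R\}\times[0,t_1]$ we have
\begin{equation}\label{eq:inner}
\sigma\lesssim R^2\big(1+R^2(1+\tau)/r^2\big)^{2m}.
\end{equation}
Moreover, there is a function $B>0$ on $\{\rho\leq R\}$, independent of $t$ and $t_1$, such that
\[
\Delta B\leq-\tfrac12\Delta\psi,\qquad B\lesssim1+\log\big(1+R^2(1+\tau)/r^2\big).
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ with $\chi(b)=e^{b/2}$ for $b\leq0$, $\chi'(b)=1$ for $b\geq2$, and $0\leq\chi''\leq\chi'/2$. For a constant $A$ to be chosen, put
\[
b=\log\big(AR^2(\tau+2D)\big)-\psi,\qquad B=\chi(b).
\]
We have
\[
\Delta b=\frac{\Delta\tau}{\tau+2D}-\frac{|\partial\tau|^2}{(\tau+2D)^2}-\Delta\psi,\qquad |\partial b|^2\leq\frac{2|\partial\tau|^2}{(\tau+2D)^2}+\frac2{r^2}.
\]
Since $\chi''\leq\chi'/2$, the terms in $|\partial\tau|^2$ make a non-positive contribution to $\Delta B$. Using \eqref{eq:drift} and $(\tau+2D)^{-1}=AR^2e^{-b}r^{-2}$, we get
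\[
\Delta B\leq-\chi'\Big(\frac{c_0AR^2e^{-b}}{\sigma r^2}+\frac12\Delta\psi\Big)+\frac{2\chi''}{r^2}.
\]
Where $b\geq2$ this gives $\Delta B\leq-\frac12\Delta\psi$. Where $b\leq2$ we have $\chi'e^{-b}\geq e^{-2}/2$ and $\chi''\leq1/2$. So the same inequality holds at such a point if $\sigma\leq KR^2$ there, provided that $A\geq 6e^2K/c_0$.

By \eqref{eq:H} and Lemma \ref{lem:sections}, there is $C_0$ such that $\sigma\leq C_0R^2$ at $t=0$ and on $\{\rho=R\}$. Set $K=C_0e^{1+2m\chi(2)}$, choose $A$ accordingly, and let
\[
w=\log\sigma-\log(C_0R^2)-2mB .
\]
As long as $\sup w\leq1$, we have $\sigma\leq KR^2$ wherever $b\leq2$. Hence $\Delta B\leq-\frac12\Delta\psi$ everywhere, and $\square w\leq0$ by \eqref{eq:sigma}. The maximum principle then gives $w\leq0$. Since $\sup w$ is continuous in $t$, we conclude that $w\leq0$ on $[0,t_1]$. Finally, $\chi(b)\leq C+\max(b,0)$, which gives both bounds.
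\end{proof}

\begin{corollary}\label{cor:reg}
Assume \eqref{eq:H}. Let $\epsilon\in(0,1)$ and $R\geq1/\epsilon$. For $t\leq t_1$ and $j\geq 0$,
\begin{align*}
|\nabla^jk|+|\nabla^j\beta|&\leq C_{\epsilon,j}\,\rho^{-j}&&\text{on }\{\rho\geq\epsilon R\},\\
|\nabla^jk|+|\nabla^j\beta|&\lesssim(R/\rho)^{3/2}\rho^{-j}&&\text{on }\{\rho\geq R\}.
\end{align*}
\end{corollary}

\begin{proof}
On $\{\epsilon R\leq\rho\leq R\}$ we have $r\gtrsim\epsilon R$, so $\sigma\leq C_\epsilon R^2$ by \eqref{eq:inner}. Together with \eqref{eq:H}, this bounds $k$ and $\beta$ on $\{\rho\geq\epsilon R\}$. Lemma \ref{lem:reg}, applied at scale $\rho$, gives the first estimate. We can then regard \eqref{eq:G} as a homogeneous linear system for $G-\mathrm{Id}$, with bounded coefficients at scale $\rho$. Schauder estimates give the second estimate.
\end{proof}

\subsection{Improved decay}
For the rest of this section we rescale space by $1/R$ and time by $1/R^2$. We leave the components of $g$ and $\beta$ unchanged, and write $\rho$ for $\rho/R$. The charges become $c_j/R^2$, and the initial value $k_0=g_0-I$ satisfies $|\nabla^jk_0|\lesssim R^{-3/2}\rho^{-3/2-j}$ on $\{\rho\geq1\}$. The rescaled curve lies within distance $O(1/R)$ of a fixed union of distinct lines through the origin. In particular, for every ball $B_\lambda$ and every $s$ with $1/R\leq s\leq\lambda$,
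\begin{equation}\label{eq:vol}
\operatorname{Vol}(B_\lambda\cap\{\rho\leq s\})\lesssim s^4\lambda^2 .
\end{equation}
The same bound holds for smaller $s$, because $S$ has bounded degree.

\begin{lemma}\label{lem:decay}
Under \eqref{eq:H}, we have $|F|\lesssim\rho^{-5/2}+R^{-3/2}\rho^{-3/2}$ on $\{\rho\geq1\}$.
\end{lemma}

\begin{proof}
The linearisation of $E$ at $I$ is $L(k)_p=\partial_ik_{p\bar i}-\frac12\partial_p\tr k$. We have $L(k-k_0)=\Delta_0\alpha+i\partial v$ for a real function $v$, and $d\Imag(i\partial v)=0$. Therefore, on $\{\rho\geq1\}$,
\begin{equation}\label{eq:F}
(\partial_t-\Delta_0)F=d\mathcal R,\qquad \mathcal R=\Imag\big(E-L(k)+L(k_0)\big).
\end{equation}
Corollary \ref{cor:reg} gives $|\mathcal R|\lesssim\rho^{-7/2}+R^{-3/2}\rho^{-5/2}$.

It suffices to estimate $F$ at a point $(z,t_*)$ with $\rho(z)$ large. Let $\Phi$ be a constant unit $4$-form multiplied by the backward heat kernel of $\Delta_0$ centred at $(z,t_*)$. Let $\chi=\chi(\rho)$ vanish near $\{\rho\leq1\}$ and equal $1$ on $\{\rho\geq2\}$. Testing \eqref{eq:F} against $\chi\Phi$ would give errors of size $|\Phi|$ on the shell $\{1\leq\rho\leq2\}$, and hence only $\rho^{-2}$ decay. We use $dF=0$ to gain a derivative.

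Outside a fixed ball $\mathcal B$, the shell lies in disjoint tubes of fixed radius about the asymptotic lines. On each tube, let $\mathcal K$ be the homotopy operator of the linear contraction onto the line. A $4$-form restricts to zero on the line, so $\Phi=d\mathcal K\Phi+\mathcal Kd\Phi$. Let $\Xi$ be $\mathcal K\Phi$ times a cut-off function which vanishes on $\mathcal B$ and equals $1$ outside $2\mathcal B$. Set
\[
\widehat\Phi=\chi\Phi+d\chi\wedge\Xi .
\]
We call an \emph{error} any form supported in the shell whose size at $z'$ is at most a constant times the supremum of $|\nabla\Phi|+|\nabla^2\Phi|$ on a ball of fixed radius about $z'$. On $2\mathcal B$ we also allow a term $|\Phi|$. Then
\[
d\widehat\Phi=\chi\,d\Phi+d\chi\wedge(\Phi-d\Xi)=\chi\,d\Phi+\text{error},
\]
and likewise $d^*d\widehat\Phi=\chi\,d^*d\Phi+\text{error}$. Since $\partial_t\Phi=-\Delta_0\Phi$, we also have $\partial_t\widehat\Phi=\chi\,\partial_t\Phi+\text{error}$.

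The forms $dd^*\widehat\Phi$ and $d(\chi\,d^*\Phi)=\chi\,dd^*\Phi+\text{error}$ are differentials of rapidly decaying forms supported in $\{\rho\geq1\}$. Their wedge products with $F$ therefore integrate to zero. As $\Delta_0=-\frac14(dd^*+d^*d)$, we obtain
\[
\int F\wedge(\partial_t+\Delta_0)\widehat\Phi=\int F\wedge\chi(\partial_t+\Delta_0)\Phi+\int F\wedge\text{error}=\int F\wedge\text{error}.
\]
Now test \eqref{eq:F} against $\widehat\Phi$, integrate $d\mathcal R$ by parts, and use $F=0$ at $t=0$. Both $F$ and $\mathcal R$ are bounded on the shell, and $\int|\nabla^j\Phi(z',t)|\,dt\lesssim|z-z'|^{-4-j}$. Hence
\[
|F(z,t_*)|\lesssim\int_{\rho\geq1}\frac{|\mathcal R|_{\max}(z')}{|z-z'|^5}\,dz'+\int_{1\leq\rho\leq2}\frac{dz'}{|z-z'|^5}+|z|^{-4},
\]
where $|\mathcal R|_{\max}$ is the supremum of $|\mathcal R|$ in time. By \eqref{eq:vol}, we have $\int_{\rho\geq1}|z-z'|^{-5}\rho^{-p}\,dz'\lesssim\rho(z)^{1-p}$ for $1<p<4$. The shell integral is $O(\rho(z)^{-3})$. The lemma follows.
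\end{proof}

\subsection{A Lelong--Jensen inequality}
The trace of the Bianchi identity with respect to $I$ is the following equation of distributions on $\C^3$. We write it in the unscaled variables, with $dA_j$ the area measure of $S_j$:
\begin{equation}\label{eq:trB}
\Delta_0k_{p\bar q}+\partial_p\partial_{\bar q}\tr k-\partial_p\partial_{\bar i}k_{i\bar q}-\partial_{\bar q}\partial_ik_{p\bar i}=-\pi^2\sum_jc_j\,\pi^\perp_{p\bar q}\,dA_j .
\end{equation}
The next lemma adapts the classical monotonicity formula for positive currents (cf.\ \cite{Skoda}).

\begin{lemma}\label{lem:mass}
Under \eqref{eq:H}, every unit ball in the rescaled variables satisfies $\int_{B_1(z)}\tr k\lesssim R^{-1/2}$.
\end{lemma}

\begin{proof}
Take the trace of \eqref{eq:trB} and rescale. For a compactly supported function $u$ we get
\[
\int\big(\tr k\,\Delta_0u-k_{i\bar j}u_{j\bar i}\big)=-\pi^2R^{-2}\sum_jc_j\int_{S_j}u\,dA .
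\]
Let $s=|z'-z|^2$ and $u=(1+s)^{-1}$. Since $k\geq0$,
\[
\tr k\,\Delta_0u-k_{i\bar j}u_{j\bar i}\leq\tr k\,(2u'+su'')=-2(1+s)^{-3}\tr k .
\]
Cut off $u$ between the radii $L\geq2$ and $2L$. The curve $S$ has quadratic area growth, so
\begin{equation}\label{eq:LJ}
\int_{B_1(z)}\tr k\lesssim R^{-2}\log L+L^{-4}\int_{B_{2L}(z)\setminus B_L(z)}\tr k .
\end{equation}

On $\{\rho\leq1\}\setminus B_1(0)$, the estimates \eqref{eq:sigma} and \eqref{eq:inner} give $\tr k\lesssim\rho^{-2}(1+|\log\rho|)^{2m}$. By \eqref{eq:vol}, this function has bounded integral over unit balls. Applying \eqref{eq:LJ} with $z=0$ and $L=2$ bounds the integral of $\tr k$ over $B_1(0)$ as well. Thus $\tr k$ has bounded integral over every unit ball.

The set $\{\rho\leq1\}\cap B_{2L}(z)$ is covered by $O(L^2)$ unit balls. On the rest of $B_{2L}(z)$ we use Lemma \ref{lem:decay} and \eqref{eq:vol}. This gives
\[
\int_{B_{2L}(z)}\tr k\lesssim L^2+L^{7/2}+R^{-3/2}L^{9/2}.
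\]
Now take $L=R$ in \eqref{eq:LJ}.
\end{proof}

\subsection{Closing the argument}

\begin{prop}\label{prop:uniform}
There is $R_0$ such that \eqref{eq:H} holds for all $R\geq R_0$ and all $t_1>0$.
\end{prop}

\begin{proof}
The supremum of $\rho^{3/2}|F|$ over $\{\rho\geq1\}$ vanishes at $t=0$, and it is continuous in $t$ by Proposition \ref{prop:long}. So it suffices to show that, for large $R$, hypothesis \eqref{eq:H} implies $|F|\leq\frac12\rho^{-3/2}$. By Lemma \ref{lem:decay} this holds on $\{\rho\geq L_0\}$ for a fixed $L_0$. It remains to show that $F\to0$ uniformly on $\{\rho\geq1\}$ as $R\to\infty$.

Fix $\epsilon>0$. Interpolate between Lemma \ref{lem:mass} and Corollary \ref{cor:reg}. We get
\[
|k|+|\nabla k|\leq C_\epsilon R^{-\theta}\quad\text{on }\{\rho\geq\epsilon\}
\]
for some $\theta\in(0,1)$. The same bound then holds for $k-k_0$ and for $\db\beta=T-T^0$.

Let $\rho(z)\geq1$. We claim that there is a unit vector $e$ such that $\rho(z+\zeta e)\geq\epsilon(1+|\zeta|)$ for all $\zeta\in\C$, with $\epsilon>0$ independent of $z$ and $R$. Indeed, it suffices that $e$ make a definite angle with each of the finitely many complex planes spanned by $z$ and an asymptotic line. Apply the Cauchy--Pompeiu formula to the components of $\beta$ on the disc $|\zeta|\leq L$, and use \eqref{eq:H} on its boundary. We obtain $|\beta(z)|\lesssim L^{-3/2}+LR^{-\theta}$. Taking $L=R^{\theta/2}$ completes the proof.
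\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

We return to the unscaled variables. Lemma \ref{lem:barrier} and Corollary \ref{cor:reg} now hold for all time and every $R\geq R_0$. Taking $R=R_0$, we have, uniformly in $t$,
\begin{equation}\label{eq:final}
\sigma\lesssim(1+|\log\rho|)^{2m}\ \text{ on }\{\rho\leq1\},\qquad |\nabla^jk|\lesssim\rho^{-3/2-j}\ \text{ on }\{\rho\geq1\}.
\end{equation}

\subsection{Passing to the limit}

\begin{lemma}
As $t\to\infty$, $E\to0$ locally uniformly on $M$.
\end{lemma}

\begin{proof}
Fix $R\geq R_0$ and $\theta>0$. On $\{\rho\leq R\}$, the function $Y=\tau+2DB$ satisfies $\Delta Y\leq-c_0/\sigma$, by \eqref{eq:drift} and Lemma \ref{lem:barrier}. Let $w=|E|^2-\theta Y$.

Since $|E|\lesssim1$, we have $\tau\lesssim1/\theta$ wherever $w\geq0$. By \eqref{eq:inner}, $\sigma$ is bounded on that set, uniformly in $t$. So $\square w\leq-\epsilon$ there, for some $\epsilon=\epsilon(R,\theta)>0$. On $\{\rho=R\}$ we have $|E|^2\lesssim R^{-2}$ by Corollary \ref{cor:reg}. The maximum principle gives $w\leq\max(CR^{-2},C-\epsilon t)$. Hence $\limsup_{t\to\infty}|E|^2\leq CR^{-2}+\theta Y$, locally uniformly. Let $\theta\to0$ and then $R\to\infty$.
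\end{proof}

By \eqref{eq:final} and Lemma \ref{lem:reg}, along some sequence $t_i\to\infty$ the metrics $G_{t_i}$ and $g_{t_i}$ converge smoothly on compact subsets of $M$. The limit $g\geq I$ is pluriclosed and has $E=0$, so it solves the IIB system on $M$.

The bound $\tr_Ig_t\lesssim\rho^{-2}(1+|\log\rho|)^{2m}$ near $S$ is locally integrable. By dominated convergence, $dd^c\omega=-4\pi^2\sum c_j\delta_{S_j}$. The other two equations of \eqref{eq:IIB} also hold across $S$. For the first this is clear. For the second, note that $|a|\lesssim\tr_Ig$, so the boundary terms on small tubes about $S$ tend to zero. This proves Theorem \ref{thm:A}(1). Part (4) follows from \eqref{eq:final}, Lemma \ref{lem:sections} and $\det(G_0^{-1}G)=1$.

\subsection{Completeness}
The powers of $|\log\rho|$ in \eqref{eq:final} are too large to give completeness directly. We control instead the rate at which $G$ varies along a path.

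The standard frames at infinity extend $\cQ|_S$ to a holomorphic bundle on $\bar S$. Every holomorphic bundle on a compact connected Riemann surface has a holomorphic connection with at most a simple pole at one prescribed point. This follows from the criterion of Atiyah and Weil, applied to each indecomposable summand \cite{Atiyah,BDP}. We therefore fix a holomorphic connection on $\cQ|_S$ with at most simple poles at infinity.

Let $\cU_\nu$ be the charts meeting $\bar S$. We may assume that those at infinity are pairwise disjoint and that the others are relatively compact in $\C^3$. We may also assume that the standard frames are defined on slightly larger charts. In the standard frame over $S\cap\cU_\nu$, the connection is $d+A_\nu(x)\,dx$. The same formula defines a flat holomorphic connection $\nabla^\nu$ on $\cU_\nu\setminus\Pi$. Put $\Upsilon^\nu=\nabla-\nabla^\nu$.

\begin{lemma}\label{lem:Ups}
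On $\cU_\nu\cap\{\rho\leq1\}$ we have $|\Upsilon^\nu|^2\lesssim1+\log(1+|\log\rho|)$, uniformly in $t$.
\end{lemma}

\begin{proof}
Take $R=R_0$, and let $B$ be as in Lemma \ref{lem:barrier}. By bounded geometry and Lemma \ref{lem:reg}, $|\Upsilon^\nu|\lesssim1$ at $t=0$ and on $\{\rho=1\}$.

On overlaps, $\nabla^\nu-\nabla^{\nu'}$ is a holomorphic $1$-form whose pull-back to $S$ vanishes. So it has the form $O(|y|)\,dx+O(1)\,dy$. By Lemma \ref{lem:sections}, $|dy|_g\lesssim\rho\sqrt\sigma$, and the $G$--norm of a bounded endomorphism is at most a power of $\sigma$. Thus \eqref{eq:final} gives
\begin{equation}\label{eq:overlap}
|\Upsilon^\nu-\Upsilon^{\nu'}|\lesssim\rho\,\sigma^C\lesssim(1+B)^{-1/2}.
\end{equation}

Choose smooth functions $\theta_\nu\colon\PP^3\to[-1,0]$, equal to $-1$ near $\partial\cU_\nu$, whose zero sets in the $\cU_\nu$ cover $\{\rho\leq1\}$. Then $|\Delta\theta_\nu|\leq C_1\Delta\psi$ for some $C_1\geq1$. For a large constant $K$, put
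\[
w_\nu=|\Upsilon^\nu|^2+K\theta_\nu-2C_1K(1+B),\qquad w=\max_\nu w_\nu ,
\]
where the maximum is over the charts containing the given point. By Lemmas \ref{lem:sub}(iii) and \ref{lem:barrier}, $\square w_\nu\leq0$. Moreover $w\leq0$ at $t=0$ and on $\{\rho=1\}$.

Suppose that $w\leq1$ up to some time. At a point near $\partial\cU_\nu$, choose $\nu'$ with $\theta_{\nu'}=0$. Then $|\Upsilon^{\nu'}|^2\lesssim K(1+B)$, and \eqref{eq:overlap} gives
\[
w_\nu\leq w_{\nu'}-K+C\sqrt K<w_{\nu'}.
\]
So $w$ is locally a maximum of smooth subsolutions, and the maximum principle gives $w\leq0$. Since $\sup_\nu\sup w_\nu$ is continuous in $t$, we have $w\leq0$ for all time.
\end{proof}

The estimate of Lemma \ref{lem:Ups} passes to the limit metric. Suppose that a divergent path in $M$ has finite length. Since $g\geq I$, it converges to a point of $S$. Near that point, use a $\nabla^\nu$--parallel frame and put
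\[
f=\log\big(e+|\log\rho|+\tr G\big).
\]
We have $|d\log\tr G|_g\lesssim|\Upsilon^\nu|\lesssim\sqrt f$. We also have $|d\log\rho|_g\lesssim\sqrt{\tr G}$, by Lemma \ref{lem:sections}. Hence $|df|_g\lesssim\sqrt f$, so $\sqrt f$ is Lipschitz for $g$. But $f\to\infty$ along the path, a contradiction. This proves Theorem \ref{thm:A}(2).

\subsection{Asymptotic behaviour}
Write
\[
a^{i\bar j}=\big(1+\tfrac12\tr k\big)\delta_{ij}-k_{j\bar i}+q^{i\bar j}.
\]
By \eqref{eq:final}, $|\nabla^jq|\lesssim\rho^{-3-j}$ on $\{\rho\geq1\}$, and $q$ has bounded integral over unit balls. The equation $\partial_ia^{i\bar j}=0$ holds on $\C^3$ and says that $L(k)_j=\partial_iq^{i\bar j}$. Substituting this in \eqref{eq:trB} gives
\[
\Delta_0k=-\pi^2\sum_jc_j\pi^\perp dA_j+\mathcal Dq,
\]
where $\mathcal D$ is a homogeneous second order operator with constant coefficients.

The fundamental solution of $\Delta_0$ is $\Gamma=-\pi^{-3}|z|^{-4}$. The averages of $|k|$ over large balls tend to zero, so there is no harmonic term. Hence $k$ is the integral in \eqref{eq:asymp} plus $\mathcal D\Gamma*q$.

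To estimate $\mathcal D\Gamma*q$ at $z$, split $q$ by a cut-off function on the ball of radius comparable to $\rho(z)$ about $z$. On this ball use the derivative bounds on $q$. Outside it use $|\nabla^j\mathcal D\Gamma|\lesssim|z|^{-6-j}$ and \eqref{eq:vol}. This gives $|\nabla^j(\mathcal D\Gamma*q)|\lesssim\rho^{-3-j}$. Finally, $e^{4\phi}=\det g\to1$. The proof of Theorem \ref{thm:A} is complete. \qed

\subsection{The holonomy of the Bismut connection}
If $S$ is not a line, it has degree $d\geq2$. By admissibility it has $d$ distinct asymptotic directions $l_1,\dots,l_d$. Let $c(l_i)$ be the charge of the corresponding component. By \eqref{eq:asymp},
\[
g(\lambda z)=I+\lambda^{-2}\sum_i\frac{c(l_i)\,\pi^\perp_{l_i}}{\operatorname{dist}(z,l_i)^2}+o(\lambda^{-2})\qquad\text{as }\lambda\to\infty,
\]
smoothly on compact sets disjoint from the $l_i$. So the Bismut connections of the rescaled metrics converge to the flat connection. Their curvatures, multiplied by $\lambda^2$, converge to $\sum_i\mathsf R_i$, where $\mathsf R_i$ is the linearised curvature of the Callan--Harvey--Strominger solution along $l_i$.

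The tensor $\mathsf R_i$ is invariant under translation along $l_i$, and is homogeneous of degree $-4$ in the normal directions. By the curvature formula in \cite[\S3.2.1]{FGF}, it depends linearly on the trace-free Hessian of $\operatorname{dist}(\cdot,l_i)^{-2}$. The computation there shows that at every point its values span $\mathfrak{su}(l_i^\perp)\cong\mathfrak{su}(2)$.

Fix $z_0$ off the lines. Along a sequence $\lambda\to\infty$, the holonomy algebras at $\lambda z_0$ converge to a subalgebra $\mathfrak h\subset\mathfrak{su}(3)$ of the same dimension. A holonomy algebra contains all parallel transports of the curvature. Hence $\mathfrak h$ contains all values of $\sum_i\mathsf R_i(z)$. Letting $z$ approach $l_i\setminus\{0\}$ shows that $\mathfrak h\supset\mathfrak{su}(l_i^\perp)$ for each $i$.

As a module over $\mathfrak{su}(l_1^\perp)$, we have $\mathfrak{su}(3)=\mathfrak{su}(2)\oplus\R\oplus\C^2$. So the only proper subalgebras containing $\mathfrak{su}(l_1^\perp)$ are itself and $\mathfrak u(l_1^\perp)$. Neither contains $\mathfrak{su}(l_2^\perp)$. Therefore $\mathfrak h=\mathfrak{su}(3)$. Since the holonomy group is contained in $\mathrm{SU}(3)$, it equals $\mathrm{SU}(3)$.

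The metric is not K\"ahler. Otherwise the bound $\omega=O(\rho^{-2}|\log\rho|^{2m})$ would give $d\omega=0$ as a current on $\C^3$, contradicting \eqref{eq:IIB}. Finally, $M$ is simply connected because $S$ has real codimension four. The Gysin sequence gives $b_3(M)=b_0(S)$ and $b_4(M)=b_1(S)$. Both are arbitrarily large for disjoint unions of curves of large genus. This proves Theorem \ref{thm:B}. \qed

\end{document}
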